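\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}

\title{Stillman uniformity for algebraic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

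\begin{document}

\begin{abstract}
Stillman's conjecture, now a theorem, says that the syzygies of a few polynomials of low degree are no more complicated than those of polynomials in a bounded number of variables. We prove the corresponding statement for algebraic cycles. If a projective scheme is cut out by equations of degree at most $d$ then, after inverting $d!$, its Chow groups and higher Chow groups in bounded codimension agree with those of a linear section of bounded dimension. There is no hypothesis on the singularities or on the number of equations, and the bound is polynomial in the codimension. We also show that forms of high strength behave like independent variables with respect to these groups.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}

Let $\bk$ be a field and let $X \subset \bP^n_{\bk}$ be a closed subscheme. Write $\CH_j(X)$ for the Chow group of $j$-dimensional cycles on $X$, and $\CH_j(X,m)$ for Bloch's higher Chow groups, so that $\CH_j(X,0)=\CH_j(X)$. We are interested in the case where $X$ is defined by equations of low degree, $n$ is very large, and $j$ is close to $n$. If $X$ is singular then these groups can be large and complicated. Our main result says that they are always computed in a bounded number of variables.

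\begin{theorem} \label{mainthm}
Let $\bk$ be an infinite field, and let $X \subset \bP^n_{\bk}$ be the zero locus of any number of forms of degree at most $d$. Suppose that
\begin{displaymath}
n > s(d,c) := (c+1)\binom{c+d}{d-1}+c.
\end{displaymath}
Then, for a general hyperplane $H$, the restriction map
\begin{displaymath}
\CH_j(X,m)[1/d!] \to \CH_{j-1}(X \cap H,m)[1/d!]
\end{displaymath}
is an isomorphism for all $j \ge n-c$ and all $m$. In particular, these groups agree with those of a linear section of $X$ lying in $\bP^{s(d,c)}$.
\end{theorem}

Recall that the {\bf strength} of a form $f$ is the least $t$ such that $f=\sum_{i=1}^t g_ih_i$ with $g_i$ and $h_i$ forms of lower degree; non-zero linear forms have infinite strength. The {\bf collective strength} of several forms is the least strength of a non-trivial homogeneous linear combination of them. Our second result says that, as far as cycles are concerned, a map given by strong forms cannot be distinguished from a coordinate projection.

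\begin{theorem} \label{mainthm2}
Let $\bk$ be any field, and let $f \colon \bA^n \to \bA^r$ be given by forms of degree at most $d$ whose collective strength over $\overline{\bk}$ is sufficiently large in terms of $r$, $d$, and $c$. Then $f$ is flat, and for every morphism $Y \to \bA^r$ the pullback
\begin{displaymath}
\CH_j(Y,m)[1/d!] \to \CH_{j+n-r}(Y \times_{\bA^r} \bA^n,m)[1/d!]
\end{displaymath}
is an isomorphism for all $j \ge \dim(Y)-c$ and all $m$.
\end{theorem}

We deduce that small subalgebras can be chosen to see all cycles of bounded codimension, and we obtain an analog in higher codimension of Grothendieck's factoriality theorem; see \S \ref{s:app}.

\subsection{Motivation}

These theorems address three questions.

(a) Ananyan--Hochster \cite{AH} proved Stillman's conjecture by placing any $r$ forms of degree at most $d$ inside a subalgebra generated by a regular sequence of bounded length. Erman--Sam--Snowden \cite{ESS1,ESS2} explained this by showing that limits of polynomial rings are again polynomial rings, first over perfect fields and then over all fields. One would like to know which other invariants are governed by boundedly many variables; see \cite{ESS3} for a survey. The limit rings only contain polynomials of bounded degree, and so they give no direct access to Chow groups: neither the subvarieties of $X$ nor the rational equivalences between them have bounded degree. Theorem~\ref{mainthm} shows that uniformity holds all the same. Its bound is polynomial in $c$, whereas the explicit bounds known for Stillman's conjecture are enormous \cite{CLM}. The proof uses neither derivatives nor smoothness, so imperfect fields cause no trouble.

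(b) The Ananyan--Hochster principle asserts that forms of high strength act like independent variables. For cycles, two instances appear in \cite{AH}: prime ideals remain prime under the map $f$ of Theorem~\ref{mainthm2}, and the zero fiber of $f$ is factorial. These are statements about codimensions~0 and~1. Theorem~\ref{mainthm2} establishes the principle in every codimension, and after every base change, once $d!$ is inverted.

(c) Hartshorne \cite{Har} asked for a Lefschetz hyperplane theorem for Chow groups, and precise conjectures for smooth varieties were made by Nori \cite{Nori} and Paranjape \cite{Par}. The closest earlier results to ours concern varieties of low degree. Paranjape \cite{Par} proved that the rational Chow groups of small dimension or codimension of a smooth complete intersection are trivial when its dimension is large compared to its degree. Esnault--Levine--Viehweg \cite{ELV} gave explicit bounds for cycles of small \emph{dimension}, allowing singularities, and Bloch--Esnault--Levine \cite{BEL} decomposed the diagonal of a singular Fano hypersurface. In all of these results, the conclusion is that some group is as small as possible. Theorem~\ref{mainthm} is a Lefschetz theorem for arbitrary singular schemes, in a range where the groups need not be trivial.

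Our results fall short of the conjectures in (c), since our bounds depend on $d$. We also do not determine what happens at primes $\le d$, apart from bounding the torsion that can occur (Theorem~\ref{thm:lef}).

\subsection{Overview of proof}

The idea of controlling cycles by means of linear subspaces goes back to Roitman \cite{Roi} and is the basis of \cite{Par,ELV}; the binomial coefficient in our bound is the one from \cite{ELV}. Those papers use linear spaces inside $X$ to show that cycles vanish. We instead use linear spaces inside \emph{all the fibers} of the map defined by the equations of $X$, in order to retract the ambient space onto a hyperplane.

Let $f \colon \bA^n \to \bA^r$ be a polynomial map, let $X=f^{-1}(0)$, and let $H$ be a hyperplane. Suppose for a moment that we could choose, algebraically in $x \in \bA^n$, a linear subspace $M_x$ of dimension $c+1$ such that $f$ is constant on $x+M_x$. We could then slide $x$ along $M_x$ until it reaches $H$, without ever entering or leaving $X$. The possible endpoints form an affine space, so the choice of endpoint is invisible to Chow groups. The construction fails only where $M_x$ is parallel to $H$, and for general $H$ this happens in codimension $c+1$. We would thus obtain an inverse to restriction in codimension at most $c$.

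There is usually no such choice of $M_x$. However, there is a multivalued one, of degree dividing a power of $d!$ (Proposition~\ref{prop:planes}). This is enough to construct the inverse, which we do in \S \ref{s:lef}.

For Theorem~\ref{mainthm2}, localization reduces us to a single fiber of $f$, over an arbitrary field. Strength ensures that the projective closure of this fiber has a small singular locus. We join its generic point to a fixed $c$-plane by a chain of two linear spaces that miss the singular locus, and use the chain to show that a class is determined by its restriction to the fixed plane.

\subsection{Notation and conventions}

Throughout, $d \ge 1$ and $c \ge 0$ are integers, and we put
\begin{displaymath}
\nu=\binom{c+d}{d-1}.
\end{displaymath}
Schemes are quasi-projective over a field, and the empty scheme has dimension $-1$. We write $\bP(\cE)$ for the space of lines in $\cE$. To shorten formulas, we put $A_j(X)=\bigoplus_{m \ge 0} \CH_j(X,m)$. If $X$ has pure dimension $n$ then we put $A^q(X)=A_{n-q}(X)$.

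\section{Higher Chow groups}

We use only the following formal properties of higher Chow groups.
\begin{itemize}
\item[(C1)] The group $A_j(X)$ depends only on $X_{\rm red}$, and vanishes for $j>\dim(X)$. For $Z \subset X$ closed, there is a long exact localization sequence
\begin{displaymath}
\cdots \to \CH_j(Z,m) \to \CH_j(X,m) \to \CH_j(X \setminus Z,m) \to \CH_j(Z,m-1) \to \cdots.
\end{displaymath}
In particular, $A_j(X)=A_j(X \setminus Z)$ if $\dim(Z)<j$.
\item[(C2)] There are proper pushforwards, flat pullbacks, and refined Gysin maps $i^!$ for regular embeddings $i$. They satisfy the compatibilities of \cite[Chapter~6]{Ful}, and respect localization sequences.
\item[(C3)] Pullback along a torsor under a vector bundle is an isomorphism. If $T$ has pure dimension and $\cE$ is a vector bundle of rank $e$ on $T$, then $A^q(\bP(\cE))=\bigoplus_{i=0}^{e-1} h^i A^{q-i}(T)$, where $h$ is the hyperplane class.
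\end{itemize}
For (C1) and (C3), see \cite{Bl1,Bl2}. For (C2), see \cite{Deg,DJK}; these apply because higher Chow groups are motivic cohomology groups with supports \cite{Voe}. The restriction map in Theorem~\ref{mainthm} is the Gysin map of $H \subset \bP^n$.

\begin{definition}
Let $P$ be smooth of pure dimension $n$, let $X \subset P$ be closed, and let $\alpha \in A_{n-q}(X)$. Given a morphism $\phi \colon T \to P$ and a class $\tau \in \CH_j(T)$, we let
\begin{displaymath}
\alpha \cdot_{\phi} \tau \in A_{j-q}(\phi^{-1}(X))
\end{displaymath}
be the image of $\alpha \times \tau$ under the Gysin map of the graph $T \to P \times T$.
\end{definition}

The scheme $T$ may be singular here. Exactly as in \cite[\S 8.1]{Ful}, property (C2) gives the following rules.
\begin{itemize}
\item[(P1)] If $g \colon T' \to T$ is proper and $\tau' \in \CH_j(T')$ then $g_*(\alpha \cdot_{\phi g} \tau')=\alpha \cdot_{\phi} g_*\tau'$.
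\item[(P2)] If $g \colon T' \to T$ is smooth, or is a base change of a regular embedding, and $g^!$ denotes the associated pullback or Gysin map, then $g^!(\alpha \cdot_{\phi} \tau)=\alpha \cdot_{\phi g} g^!\tau$.
\item[(P3)] We have $\alpha \cdot_{\rm id} [P]=\alpha$. If $i \colon P' \to P$ is an embedding with $P'$ smooth, and $\phi \colon T \to P'$ is a morphism, then $(i^!\alpha) \cdot_{\phi} \tau=\alpha \cdot_{i\phi} \tau$.
\end{itemize}

\section{Linear spaces in fibers}

We first construct linear spaces on which given polynomials are constant. We need to keep track of the fields over which they are defined.

\begin{lemma} \label{lem:bezout}
Let $W$ be a vector space of dimension $>e$ over a field $F$, and let $h_1, \ldots, h_e$ be forms on $W$ (possibly zero) of positive degrees $d_1, \ldots, d_e$. Then their common zero locus in $\bP(W)$ carries a zero-cycle of degree $d_1 \cdots d_e$.
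\end{lemma}

\begin{proof}
Intersect the class of an $e$-plane successively with the pseudo-divisors defined by the $h_i$, as in \cite[\S 2.3]{Ful}.
\end{proof}

\begin{proposition} \label{prop:planes}
There is a positive integer $N=N(r,d,c)$, dividing a power of $d!$, with the following property. Let $W$ be a vector space of dimension $>r\nu+c$ over a field $F$, and let $g_1, \ldots, g_r$ be polynomials on $W$ of degree at most $d$. Then there are finitely many finite extensions $F_a/F$, integers $n_a$, and $(c+1)$-dimensional subspaces $M_a \subset W \otimes F_a$, such that each $g_i$ restricts to a constant polynomial on each $M_a$, and
\begin{displaymath}
\sum_a n_a [F_a:F]=N.
\end{displaymath}
In particular, if $\ell>d$ is prime then some $[F_a:F]$ is prime to $\ell$.
\end{proposition}

\begin{proof}
We add one basis vector at a time. Suppose that $0 \le i \le c$ and that, over some finite extension $F'$, we have independent vectors $v_1, \ldots, v_i$ on whose span the given polynomials are constant. Let $v$ vary in a complement of this span, which has dimension $>r\nu$. We need to kill the coefficient in
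\begin{displaymath}
g_k(t_1v_1+\cdots+t_iv_i+tv)
\end{displaymath}
of each monomial in $t_1, \ldots, t_i, t$ that has degree at most $d$ and is divisible by $t$. For each $k$ there are $\binom{i+d}{d-1} \le \nu$ such monomials. If $t$ has exponent $e$ in the monomial then the coefficient is a form of degree $e$ in $v$.

Let $N_i$ be the product of the degrees of all these forms. It depends only on $r$, $d$, and $i$, and divides a power of $d!$. By Lemma~\ref{lem:bezout}, there are solutions $v \ne 0$ over finite extensions of $F'$ such that some integer combination of the degrees of these extensions equals $N_i$. Since degrees multiply in towers, the result follows with $N=N_0 \cdots N_c$.
\end{proof}

\section{The Lefschetz theorem} \label{s:lef}

\subsection{Main theorem and initial reductions}

We deduce Theorem~\ref{mainthm} from the following affine statement, which has integer coefficients.

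\begin{theorem} \label{thm:lef}
Let $\bk$ be any field, let $V=\bA^n_{\bk}$, and let $f \colon V \to \bA^r$ be given by polynomials of degree at most $d$. Suppose that $n \ge r\nu+c+2$. Then there is a dense open subset $\cU \subset V^* \setminus \{0\}$ with the following property. Let $K/\bk$ be a field extension, let $i \colon H \to V_K$ be the kernel of an element of $\cU(K)$, and let $X=f^{-1}(S)$ for a closed subset $S \subset \bA^r_K$. Then for each $j \ge n-c$ there is a homomorphism
\begin{displaymath}
\rho \colon A_{j-1}(X \cap H) \to A_j(X)
\end{displaymath}
such that $\rho \circ i^!$ and $i^! \circ \rho$ are both multiplication by $N=N(r,d,c)$.
\end{theorem}

We first remove the dependence on the number of equations.

\begin{corollary} \label{cor:affine}
Let $\bk$ be infinite, and let $X \subset \bA^n$ be the zero locus of any number of polynomials of degree at most $d$. Suppose that $n \ge (c+1)\nu+c+2$. If $H$ is a general hyperplane through the origin then the kernel and cokernel of $A_j(X) \to A_{j-1}(X \cap H)$ are killed by $N(c+1,d,c)$ for all $j \ge n-c$.
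\end{corollary}

\begin{proof}
Choose linear combinations $f_1, \ldots, f_{c+1}$ of the given polynomials such that $f_k$ does not vanish identically on any component of $V(f_1, \ldots, f_{k-1})$ that is not contained in $X$. Their zero locus is $X'=X \cup Z$, where $Z$ is closed and $\dim(Z) \le n-c-1$. For general $H$ we have $\dim(Z \cap H) \le n-c-2$. By (C1), the pushforwards $A_j(X) \to A_j(X')$ and $A_{j-1}(X \cap H) \to A_{j-1}(X' \cap H)$ are isomorphisms. They commute with $i^!$, and Theorem~\ref{thm:lef} applies to $X'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
We invert $d!$ throughout. Let $X^{\times} \subset \bA^{n+1} \setminus \{0\}$ be the punctured cone over $X$. Corollary~\ref{cor:affine} applies to the cone, and removing the origin does not affect the groups in question. Thus restriction $A_{j+1}(X^{\times}) \to A_j((X \cap H)^{\times})$ is an isomorphism for $j \ge n-c$.

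Now, $X^{\times}$ is the complement of the zero section in a line bundle over $X$. By (C1) and (C3), we obtain a long exact sequence
\begin{displaymath}
\cdots \to \CH_{j+1}(X,m) \to \CH_j(X,m) \to \CH_{j+1}(X^{\times},m) \to \CH_{j+1}(X,m-1) \to \cdots.
\end{displaymath}
Restriction maps it to the corresponding sequence for $X \cap H$. The theorem is trivial for $j>n$, and so it follows from the five lemma by descending induction on $j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lef}}

Let $G=\Gr(c+1,V)$. We begin with the multivalued choice of linear spaces promised in the introduction.

\begin{lemma} \label{lem:T}
There is a closed subscheme $T \subset V \times G$ of pure dimension $n$, and a class $\tau \in \CH_n(T)$, satisfying the following conditions:
\begin{enumerate}
\item[(a)] For each geometric point $(x,M)$ of $T$, the map $f$ is constant on $x+M$.
\item[(b)] The closed subset $T_1 \subset T$ where $x \in M$ has dimension at most $n-1$.
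\item[(c)] The projection $\pi \colon T \to V$ satisfies $\pi_*\tau=N[V]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F=\bk(V)$, let $x \in V(F)$ be the generic point, and let $W \subset V_F$ be a complement to the line through $x$. Since $\dim(W)=n-1>r\nu+c$, we can apply Proposition~\ref{prop:planes} to the polynomials $u \mapsto f_k(x+u)$ on $W$. Let $T_a$ be the closure of the image of the point $(x,M_a) \colon \Spec(F_a) \to V \times G$. Put
\begin{displaymath}
T=\bigcup_a T_a, \qquad \tau=\sum_a n_a [F_a:\bk(T_a)] \cdot [T_a].
\end{displaymath}
Condition (a) is closed and holds at the generic points of $T$. Condition (b) holds since $x \notin M_a$. Condition (c) is the identity $\sum n_a[F_a:F]=N$.
\end{proof}

For a hyperplane $H=\ker(\lambda)$, put
\begin{displaymath}
D=\{(x,M) \in T \mid M \subset H\}, \qquad T_H=\pi^{-1}(H).
\end{displaymath}

\begin{lemma} \label{lem:general}
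There is a dense open subset $\cU \subset V^* \setminus \{0\}$ such that for $\lambda \in \cU$ we have
\begin{displaymath}
\dim(D) \le n-c-1, \qquad \dim(D \cap T_H) \le n-c-2.
\end{displaymath}
\end{lemma}

\begin{proof}
Let $T'$ be a scheme and let $\cE \subset V \otimes \cO_{T'}$ be a subbundle of rank $e$. The pairs $(t,\lambda)$ with $\lambda \vert_{\cE_t}=0$ form a vector bundle of rank $n-e$ over $T'$. Thus a general $\lambda$ vanishes on $\cE_t$ along a locus that is empty or has dimension at most $\dim(T')-e$.

For the first bound, apply this to the subspaces $M$ over $T$. For the second, apply it to the subspaces $M$ over $T_1$, and to the $(c+2)$-dimensional subspaces spanned by $M$ and $x$ over $T \setminus T_1$.
\end{proof}

Fix $K$, $H$, $S$, and $j$ as in the theorem, and extend scalars to $K$. Let $b \colon E \to T$ be the tautological vector bundle, whose points are triples $(x,M,v)$ with $v \in M$, and define
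\begin{displaymath}
a \colon E \to V, \qquad a(x,M,v)=x+v.
\end{displaymath}
Put $T_X=\pi^{-1}(X)$. By Lemma~\ref{lem:T}(a), we have $f(x+v)=f(x)$ on $E$, and so we have an equality of closed subsets
\begin{equation} \label{eq:key}
a^{-1}(X)=b^{-1}(T_X).
\end{equation}
This is the only property of $X$ that we will use.

Let $T^{\circ}=T \setminus D$ and $E'=a^{-1}(H) \cap b^{-1}(T^{\circ})$, and let
\begin{displaymath}
a' \colon E' \to H, \qquad b' \colon E' \to T
\end{displaymath}
be the restrictions of $a$ and $b$. Over $T^{\circ}$, the functional $\lambda$ is non-zero on each $M$. Hence $E' \to T^{\circ}$ is a torsor under the rank $c$ vector bundle with fibers $M \cap H$. Since $\dim(D)<j$, it follows from (C1) and (C3) that
\begin{displaymath}
b'^* \colon A_j(T_X) \to A_{j+c}(b'^{-1}(T_X))
\end{displaymath}
is an isomorphism.

Let $\beta \in A_{j-1}(X \cap H)$. By \eqref{eq:key}, the class $\beta \cdot_{a'} b'^*\tau$ lies in the target of this isomorphism. There is thus a unique class $\gamma(\beta) \in A_j(T_X)$ satisfying
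\begin{equation} \label{eq:gamma}
b'^*\gamma(\beta)=\beta \cdot_{a'} b'^*\tau.
\end{equation}
We define $\rho(\beta)=\pi_*\gamma(\beta)$. The next two lemmas complete the proof of the theorem.

\begin{lemma}
For $\alpha \in A_j(X)$, we have $\rho(i^!\alpha)=N\alpha$.
\end{lemma}

\begin{proof}
By \eqref{eq:key}, the class $\alpha \cdot_a b^*\tau$ lives on the vector bundle $b^{-1}(T_X)$. By (C3), we can write
\begin{displaymath}
\alpha \cdot_a b^*\tau=b^*\delta
\end{displaymath}
with $\delta \in A_j(T_X)$. We restrict this identity in two ways, using (P2). On the zero section of $E$ the map $a$ agrees with $\pi$, and so $\delta=\alpha \cdot_{\pi} \tau$. On $E'$, which is a Cartier divisor in $b^{-1}(T^{\circ})$, the map $a$ agrees with $ia'$, and so (P3) gives
\begin{displaymath}
(i^!\alpha) \cdot_{a'} b'^*\tau=b'^*\delta.
\end{displaymath}
Comparing with \eqref{eq:gamma}, we find $\gamma(i^!\alpha)=\alpha \cdot_{\pi} \tau$. By (P1) and Lemma~\ref{lem:T}(c), this class pushes forward to $N\alpha$.
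\end{proof}

\begin{lemma}
For $\beta \in A_{j-1}(X \cap H)$, we have $i^!\rho(\beta)=N\beta$.
\end{lemma}

\begin{proof}
Write $\pi_H \colon T_H \to H$ for the restriction of $\pi$. We claim that
\begin{equation} \label{eq:claim}
i^!\gamma(\beta)=\beta \cdot_{\pi_H} i^!\tau
\end{equation}
in $A_{j-1}(T_X \cap T_H)$. Since $\dim(D \cap T_H)<j-1$, it suffices to check this over $T_H^{\circ}=T_H \setminus D$.

Let $E''=b'^{-1}(T_H^{\circ})$, and let $a'' \colon E'' \to H$ and $b'' \colon E'' \to T_H$ be the restrictions of $a'$ and $b'$. Apply the Gysin map $i^!$, formed with respect to $\pi b' \colon E' \to V$, to \eqref{eq:gamma}. By (C2) and (P2), we obtain
\begin{displaymath}
b''^*i^!\gamma(\beta)=\beta \cdot_{a''} b''^*i^!\tau.
\end{displaymath}
If $x \in H$ then $x+0 \in H$, and so the torsor $E'' \to T_H^{\circ}$ has the section $z(x,M)=(x,M,0)$. Moreover, $a''z=\pi_H$. Applying $z^!$ to the above identity proves \eqref{eq:claim}.

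Now push \eqref{eq:claim} forward to $H$. The left side becomes $i^!\rho(\beta)$. Since $\pi_{H*}i^!\tau=i^!\pi_*\tau=N[H]$, the right side becomes $N\beta$.
\end{proof}

\begin{example}
For a single quadric, Theorem~\ref{thm:lef} requires $n \ge 2c+4$. This is close to optimal. Take $c \ge 2$ and $n=2c$, and let $X$ be the cone $x_1y_1+\cdots+x_cy_c=0$. Then $\CH_c(X) \otimes \bQ$ is one-dimensional, spanned by the class of a maximal isotropic subspace. A general hyperplane section through the origin is the cone over a smooth quadric of odd dimension, and so $\CH_{c-1}(X \cap H) \otimes \bQ=0$.
\end{example}

\section{The acyclicity theorem}

\subsection{Main theorem and initial reductions}

We now turn to Theorem~\ref{mainthm2}. It is convenient to name the property that we will verify.

\begin{definition}
Let $\Lambda$ be a subring of $\bQ$. A flat morphism $X \to Y$ of pure relative dimension is {\bf $c$-acyclic} over $\Lambda$ if, for every field $K$ and every point $\Spec(K) \to Y$, the pullback $A^q(\Spec K) \otimes \Lambda \to A^q(X \times_Y \Spec K) \otimes \Lambda$ is an isomorphism for all $q \le c$.
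\end{definition}

This property is stable under base change. It has the following consequence.

\begin{proposition} \label{prop:fibers}
Let $X \to Y$ be $c$-acyclic over $\Lambda$, of relative dimension $e$. Then the pullback $A_j(Y) \otimes \Lambda \to A_{j+e}(X) \otimes \Lambda$ is an isomorphism for all $j \ge \dim(Y)-c$.
\end{proposition}

\begin{proof}
We can assume that $Y$ is reduced, and we proceed by induction on its dimension. For a nowhere dense closed subset $Y' \subset Y$, compare the localization sequence of $Y' \subset Y$ with that of its inverse image in $X$. Pullback is an isomorphism over $Y'$, by induction. Now take the direct limit over all $Y'$. The terms for $Y \setminus Y'$ become the direct sum, over the generic points $y$ of $Y$, of the maps
\begin{displaymath}
A^q(\Spec \kappa(y)) \otimes \Lambda \to A^q(X_y) \otimes \Lambda, \qquad q=\dim(\overline{\{y\}})-j \le c.
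\end{displaymath}
These are isomorphisms by hypothesis, and the five lemma finishes the proof.
\end{proof}

For forms $f=(f_1, \ldots, f_r)$ of positive degree, let $\Sigma(f) \subset \bA^n$ be the locus where $f$ vanishes and its Jacobian matrix has rank $<r$. Put
\begin{displaymath}
w=r\nu \left( 1+\binom{c+d+1}{d} \right)+c+1, \qquad B=B(r,d,c)=2w+r+c+1.
\end{displaymath}

\begin{theorem} \label{thm:acyclic}
Let $f \colon \bA^n \to \bA^r$ be given by forms of positive degree at most $d$ over any field. If $\Sigma(f)$ is empty or has codimension at least $B$ then $f$ is $c$-acyclic over $\bZ[1/d!]$.
\end{theorem}

By \cite[Theorem~A]{AH}, if $r$ forms of degree at most $d$ over an algebraically closed field have sufficiently large collective strength in terms of $r$, $d$, and $\eta$, then they form a regular sequence and their quotient ring satisfies Serre's condition $(R_{\eta})$. In this case $\Sigma(f)$ is the singular locus of that ring. Thus Theorem~\ref{mainthm2} follows from Theorem~\ref{thm:acyclic} and Proposition~\ref{prop:fibers}.

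\subsection{Proof of Theorem~\ref{thm:acyclic}}

The main step is a projective statement. When $Z$ is empty, it is essentially the theorem of Paranjape mentioned in the introduction.

\begin{proposition} \label{prop:proj}
Let $K$ be a field, and let $X \subset \bP^n_K$ be defined by forms $f_1, \ldots, f_r$ of positive degree at most $d$. Let $Z \subset X$ be a closed subset with $\dim(Z) \le n-B$ such that $U=X \setminus Z$ is smooth of pure dimension $n-r$. Then restriction
\begin{displaymath}
A^q(\bP^n)[1/d!] \to A^q(U)[1/d!]
\end{displaymath}
is an isomorphism for $q \le c$.
\end{proposition}

\begin{proof}
It suffices to fix a prime $\ell>d$ and work with coefficients in $\bZ_{(\ell)}$. We can replace $K$ by a finite extension of degree prime to $\ell$, since pushforward exhibits the original map as a retract of the new one. We proceed in three steps.

\vskip.5\baselineskip
\textit{\textbf{Step 1:} a fixed plane.}
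After an extension of this kind (needed only if $K$ is finite), we can choose a subspace $W=W_0 \oplus W_1$ of $K^{n+1}$, with $\dim(W_0)=\dim(W_1)=w$, such that $\bP(W)$ is disjoint from $Z$. After a further such extension, Proposition~\ref{prop:planes} gives a $(c+1)$-dimensional subspace $M_0 \subset W_0$ on which the $f_k$ vanish. Thus $\bP(M_0) \subset U$. The composition
\begin{displaymath}
A^q(\bP^n) \to A^q(U) \to A^q(\bP(M_0))
\end{displaymath}
is an isomorphism by (C3). It therefore suffices to show that the second map is injective. Let $\alpha$ belong to its kernel.

Let $J$ be the union of $\bP(W)$ and all lines joining $\bP(W)$ to $Z$. This is a closed set containing $Z$, and
\begin{displaymath}
\dim(J) \le \dim(Z)+2w<n-r-c.
\end{displaymath}
By (C1), it suffices to show that $\alpha$ vanishes on each connected component $U'$ of $U \setminus J$.

\vskip.5\baselineskip
\textit{\textbf{Step 2:} a moving plane.}
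Let $F$ be the function field of $U'$, and let $x \in F^{n+1}$ represent the generic point. Consider the following polynomials in $u \in W_1 \otimes F$: the polynomials $f_k(x+u)$, and the coefficients of $f_k(y+u)$ regarded as a polynomial in $y \in M_0$. There are at most $r(1+\binom{c+d+1}{d})$ of them, and they all vanish at $u=0$. By Proposition~\ref{prop:planes} and our choice of $w$, they vanish on a $(c+1)$-dimensional subspace $M$, defined over an extension of $F$ of degree prime to $\ell$. Thus the $f_k$ vanish on $M_0+M$ and, by homogeneity, on the span of $x$ and $M$.

Let $T \subset U' \times \Gr(c+1,W_1)$ be the closure of the point $(x,M)$. The projection $\pi \colon T \to U'$ is proper and generically finite of degree prime to $\ell$. On $T$ we have three subbundles of $\cO_T^{n+1}$: the line bundle $\cL$ spanned by $x$, the tautological bundle $\cM$, and the constant bundle $\cM_0$ with fiber $M_0$. Since $U'$ is disjoint from $\bP(W)$ and $W_0 \cap W_1=0$, both $\cL \oplus \cM$ and $\cM_0 \oplus \cM$ are subbundles of $\cO_T^{n+1}$. The $f_k$ vanish on them, as they do so generically.

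We claim that both projectivizations map into $U$. The image of $\bP(\cM_0 \oplus \cM)$ lies in $\bP(W)$, which misses $Z$. If the span of $x$ and $M$ met $Z$ for some geometric point $(x,M)$ of $T$, then $x$ would lie in $J$, which it does not. This proves the claim.

\vskip.5\baselineskip
\textit{\textbf{Step 3:} following the chain.}
Consider the chain of subbundles
\begin{displaymath}
\cM_0 \subset \cM_0 \oplus \cM \supset \cM \subset \cL \oplus \cM \supset \cL.
\end{displaymath}
For each bundle $\cE$ in this chain we have a morphism $\phi \colon \bP(\cE) \to U$, and thus a class
\begin{displaymath}
\alpha_{\cE}=\alpha \cdot_{\phi} [\bP(\cE)] \in A^q(\bP(\cE)).
\end{displaymath}
By (P2), these classes are compatible with restriction to subbundles.

The first four bundles have rank $>c \ge q$. Since $A^i(T)=0$ for $i<0$, (C3) identifies $A^q(\bP(\cE))$ with $\bigoplus_{i=0}^q h^iA^{q-i}(T)$ for each of them. The first three restriction maps are therefore isomorphisms. We have $\alpha_{\cM_0}=0$ by (P3) and the choice of $\alpha$. Following the chain, we find $\alpha_{\cL}=0$. But $\bP(\cL)=T$, and (P1) gives $\pi_*\alpha_{\cL}=\deg(\pi) \cdot \alpha \vert_{U'}$. Hence $\alpha \vert_{U'}=0$.
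\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:acyclic}]
If $\Sigma=\Sigma(f)$ is empty then the $f_k$ are independent linear forms, and the result follows from (C3). Assume otherwise, and invert $d!$ throughout.

Let $K$ be an extension field, let $y \in K^r$, and let $X \subset \bP^n_K$ be defined by the forms $f_k-y_kx_0^{\deg(f_k)}$. The fiber $f^{-1}(y)$ is the complement in $X$ of the hyperplane $x_0=0$. Let $Z \subset X$ be the union of $\bP(\Sigma)$ and the locus where the Jacobian matrix of these forms has rank $<r$. The intersection of $Z$ with the hyperplane is $\bP(\Sigma)$, which has dimension at most $n-1-B$. Thus $\dim(Z) \le n-B$.

Put $U=X \setminus Z$, and let $U_{\infty}$ be its scheme-theoretic intersection with the hyperplane. Then $U$ and $U_{\infty}$ are smooth of pure dimensions $n-r$ and $n-r-1$. Every component of $X$ has dimension at least $n-r$, and so meets $U$. It follows that every fiber of $f$ has pure dimension $n-r$, and so $f$ is flat.

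Proposition~\ref{prop:proj} applies to both $U \subset \bP^n$ and $U_{\infty} \subset \bP^{n-1}$. Since $U$ meets the hyperplane transversely, restriction maps the localization sequence of $\bP^{n-1} \subset \bP^n$ to that of $U_{\infty} \subset U$. By the five lemma, the map
\begin{displaymath}
A^q(\Spec K)=A^q(\bA^n_K) \to A^q(U \setminus U_{\infty})
\end{displaymath}
is an isomorphism for $q \le c$. Finally, $U \setminus U_{\infty}$ is open in $f^{-1}(y)$ and its complement has dimension $<n-r-c$, so the target is $A^q(f^{-1}(y))$ by (C1).
\end{proof}

\section{Applications} \label{s:app}

\subsection{Small subalgebras}

A small subalgebra containing $f_1, \ldots, f_r$ accounts for all of their syzygies. We now show that it can be chosen to account for all cycles of bounded codimension as well.

\begin{theorem} \label{thm:small}
Fix a field $\bk$ and integers $r$, $d$, and $c$. There is an integer $s$ with the following property. Given any $n$ and any $f_1, \ldots, f_r \in \bk[x_1, \ldots, x_n]$ of degree at most $d$, there is a regular sequence of forms $g=(g_1, \ldots, g_t)$, with $t \le s$, such that:
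\begin{enumerate}
\item[(a)] If $\bk$ is perfect then each $f_i$ belongs to $\bk[g]$, and $g \colon \bA^n \to \bA^t$ is $c$-acyclic over $\bZ[1/d!]$.
\item[(b)] If $\bk$ is imperfect of characteristic $p$ then each $f_i^Q$ belongs to $\bk[g]$, for some power $Q$ of $p$, and $g$ is $c$-acyclic over $\bZ[1/(p \cdot d!)]$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) We use the regularization procedure of \cite{AH}. By \cite[Theorem~A]{AH} and Theorem~\ref{thm:acyclic}, there is a function $\theta$ such that any $t$ forms of degree at most $d$, with collective strength $>\theta(t)$ over $\overline{\bk}$, form a regular sequence and define a $c$-acyclic map. Start with a homogeneous basis $g_1, \ldots, g_t$ for the span of the homogeneous components of the $f_i$ of positive degree.

Suppose that some non-zero homogeneous $\overline{\bk}$-linear combination of the $g_i$ has strength at most $\theta(t)$. The span of its Galois conjugates is defined over $\bk$, and all of its elements have strength at most $t\theta(t)$ over $\overline{\bk}$. Choose a non-zero $\bk$-rational element $h$ of this span. Over a fixed perfect field, the strength of a form is bounded in terms of its degree and its strength over the algebraic closure \cite[Theorem~1.3]{BDS}. Thus $h$ is a sum of a bounded number of products of forms of lower degree over $\bk$. Replace one of the $g_i$ appearing in $h$ by these forms, and discard any linear dependencies.

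This operation can only enlarge $\bk[g]$. It lowers the number of generators in one degree, and adds a bounded number of generators in smaller degrees. By lexicographic induction on the numbers of generators of degrees $d, d-1, \ldots, 1$, the procedure ends with $t$ bounded independently of $n$.

(b) Apply (a) over the perfect closure of $\bk$ to obtain forms $g'$ and expressions $f_i=F_i(g')$. Choose a power $Q$ of $p$ such that the $Q$th powers of all coefficients of the $g'_k$ and the $F_i$ belong to $\bk$. Put $g_k=(g'_k)^Q$. Then $g$ is a regular sequence defined over $\bk$, and $f_i^Q \in \bk[g]$.

Purely inseparable field extensions do not change higher Chow groups once $p$ is inverted, so it suffices to test acyclicity at points $y$ with values in a perfect field. The fiber of $g$ over such a point is a thickening, of multiplicity $Q^t$, of the fiber of $g'$ over $y^{1/Q}$. The two pullback maps thus differ by the unit $Q^t$, and the result follows.
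\end{proof}

In either case, the zero locus $X$ of the $f_i$ is the inverse image, as a set, of a closed subset $Y \subset \bA^t$. By Proposition~\ref{prop:fibers}, with the indicated coefficients, every cycle of codimension at most $c$ on $X$ is rationally equivalent to one pulled back from $Y$, and its class on $Y$ is unique.

\subsection{Local Chow groups}

Grothendieck \cite[Expos\'e~XI]{SGA2} proved that a local complete intersection satisfying $(R_3)$ is factorial, that is, its Chow group in codimension~1 vanishes. For equations of bounded degree, we obtain a version of this in any codimension. If $R=\cO_{X,x}$, we write $\CH^q(R)$ for the direct limit of the groups $\CH^q$ of the open neighborhoods of $x$.

\begin{corollary}
Let $\bk$ be perfect, and let $s$ be as in Theorem~\ref{thm:small}. Let $R$ be a local ring of a scheme $X \subset \bA^n_{\bk}$ defined by $r$ polynomials of degree at most $d$. If $R$ satisfies $(R_s)$ then $\CH^q(R)[1/d!]=0$ for $0<q \le c$.
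\end{corollary}

\begin{proof}
By Theorem~\ref{thm:small}(a), we have $X=g^{-1}(Y)$ as schemes, with $Y \subset \bA^t$. Write $R=\cO_{X,x}$ and $y=g(x)$. Let $\mathfrak{p}$ be a minimal prime of $\mathfrak{m}_yR$. By flatness, $\mathfrak{p}$ has height $\dim(\cO_{Y,y}) \le s$, and so $R_{\mathfrak{p}}$ is regular. Regularity descends along flat local homomorphisms, so $y$ has a smooth irreducible open neighborhood $Y'$ in $Y$.

Invert $d!$. By Proposition~\ref{prop:fibers}, the map $\CH^q(Y') \to \CH^q(g^{-1}(Y'))$ is surjective. Hence so is the map $\CH^q(Y') \to \CH^q(R)$. By Chow's moving lemma, any class of positive codimension on $Y'$ is represented by a cycle whose support does not contain $y$. This map is therefore also zero.
\end{proof}

\subsection{Cycle class maps}

Finally, Theorem~\ref{mainthm} lifts algebraic cycles from a linear section to the whole scheme. It thus reduces the question of which homology classes are algebraic to a bounded number of variables.

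\begin{corollary}
In the setting of Theorem~\ref{mainthm}, suppose that $\bk=\bC$ and $j \ge n-c$. Then restriction identifies the cycle class map $\CH_j(X) \otimes \bQ \to H_{2j}(X,\bQ)$ with the cycle class map for $(j-1)$-cycles on $X \cap H$. In particular, a class in $H_{2j}(X,\bQ)$ is algebraic if and only if its restriction to $X \cap H$ is algebraic.
\end{corollary}

\begin{proof}
Restriction is an isomorphism on Chow groups by Theorem~\ref{mainthm}. We have $H_{2j}(X,\bQ)=H^{2n-2j}_X(\bP^n,\bQ)$, and $2n-2j \le 2c \le n-2$. For general $H$, the pair $(\bP^n \setminus X, H \setminus X)$ is $(n-1)$-connected \cite[Part~II, \S 1.2]{GM}. The long exact sequence for cohomology with supports then shows that restriction is an isomorphism on these homology groups too.
\end{proof}

\end{document}
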